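# A threshold for the ballisticity of a random chain with long-range self-repulsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a random walk in $\mathbb R^d$ whose points repel each other through a potential decaying like $\beta r^{-s}$. For $1<s<2$ and every $\beta>0$, the walk is shown to be ballistic in all dimensions, which confirms the rod phase predicted by physicists. With isotropic steps, the rescaled path converges to a segment of deterministic length and uniform direction. The range of $s$ is optimal: when $d\ge2$ and $s\ge2$, the isotropic chain has zero speed.

**Résumé.** Nous étudions une marche aléatoire dans $\mathbb R^d$ dont les points se repoussent selon un potentiel en $\beta r^{-s}$. Pour $1<s<2$ et tout $\beta>0$, elle est balistique en toute dimension. Si les pas sont isotropes, sa limite d'échelle est un segment de longueur déterministe, tandis que sa vitesse est nulle pour $d\ge 2$ et $s\ge2$.

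## 1. Introduction

Let $S_n=\xi_1+\dots+\xi_n$ be a random walk in $\mathbb R^d$, with law $P$. Its steps are uniform either on the unit sphere (the *isotropic* case) or on $\{\pm e_1,\dots,\pm e_d\}$ (the *lattice* case). When $d\ge2$, self-avoidance does not give the lattice walk a positive speed [3]. We will see that an arbitrarily weak repulsion does, provided that it decays slowly enough.

Fix $s>1$ and $\beta>0$, and let
$$V(r)=\beta W(r)+V_0(r),\qquad W(r)=(1+r^2)^{-s/2}.$$
Here $V_0:[0,\infty)\to[0,\infty]$ is nonincreasing, with $\sum_{j\ge1}V_0(j/2)<\infty$. The basic example is $V_0=0$. The potential $V(r)=\beta r^{-s}$ is also of this form, and on the lattice it makes the walk strictly self-avoiding. Define
$$H_n=\sum_{0\le a<b\le n}V(|S_b-S_a|),\qquad Z_n=E[e^{-H_n}],\qquad dQ_n=Z_n^{-1}e^{-H_n}\,dP .$$

**Theorem 1.** *Let $d\ge1$, $1<s<2$ and $\beta>0$.*

*(i) For both step laws and every $V_0$, there is $c>0$ such that $Q_n(|S_n|\ge cn)\to1$.*

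*(ii) In the isotropic case with $V_0=0$, there is a constant $v>0$ such that, under $Q_n$, the process $(S_{\lfloor nt\rfloor}/n)_{0\le t\le1}$ converges in law for the uniform norm to $(vtU)_{0\le t\le 1}$, where $U$ is uniform on the unit sphere.*

The restriction $s<2$ is needed.

**Theorem 2.** *Let $d\ge2$, $\beta>0$ and $V_0=0$. Assume $s\ge2$ in the isotropic case, and $s>2$ in the lattice case. Then $\max_{a\le n}|S_a|/n\to0$ in $Q_n$-probability.*

Thus, in dimension $d\ge2$, the isotropic chain with $V_0=0$ is ballistic exactly when $s<2$, whatever the value of $\beta$. For the lattice chain in dimension $d\ge 2$, we do not treat $s=2$, and we do not prove that the speed converges when $s<2$. A formal count of bending modes suggests the following refinement, which we leave open.

**Conjecture 1.** *Let $d\ge 2$, and let $V$ be bounded, positive, nonincreasing, integrable and regularly varying. The isotropic chain is ballistic if and only if $\int_1^\infty \frac{dr}{r^3V(r)}<\infty$.*

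**Discussion and earlier work.** Chains with power-law repulsion come from the theory of polyelectrolytes. Flory's argument gives them a size $n^{3/(2+s)}$, which is sub-ballistic for every $s>1$. The renormalisation analysis of Pfeuty, Velasco and de Gennes [10] for $s=d-2$, and the work of Marinari and Parisi [9] and Bouchaud, Mézard, Parisi and Yedidia [2] for general $s$, point instead to a rod phase extending up to $s=2$. Theorems 1 and 2 prove the second prediction.

The difficulty is that, for $s>1$, energy and entropy are both of order $n$. Comparing them only shows that the diameter is at least of order $n^{1/s}$. The shape of the chain is decided by a much smaller part of the energy, of order $n^{2-s}$.

To our knowledge, positive speed had not been proved for this model for any $d\ge2$ and $s\in(1,2)$ at small $\beta$. In dimension one, ballisticity was proved by Greven and den Hollander [5] for on-site repulsion, and by Kennedy [7] for a strong penalty that decays with the time lag. Other interactions that decay along the chain are studied by Procacci, Sanchis and Scoppola [11] and by Schmidt and Sellke [12]. Sub-ballisticity of self-avoiding walk is due to Duminil-Copin and Hammond [3], and was made quantitative in [1].

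We borrow several ideas. Unfolding goes back to Hammersley and Welsh [6]. Unfolding many zigzags at once, and bending a ballistic path, both appear in [3]. We measure zigzags by a variant of Łochowski's truncated variation [8]. Our proof that the speed is unique uses a principle familiar in physics, that a long-range repulsion favours finely interleaved phases over separated ones; see for instance [13].

**Plan of the paper.** Section 2 introduces the unfolding map and the equilibrium measures. Section 3 proves Theorem 1. We show there that the speed lost to zigzags of size $\delta$ is summable over dyadic $\delta$, and then that all equilibrium measures have the same speed. Section 4 proves Theorem 2.

Unless indicated otherwise, $c$ and $C$ denote positive constants depending only on the model.

## 2. Preliminaries

### 2.1. Reflections and zigzags

If every step satisfies $\xi_t\cdot e_1\ge1/2$, then $H_n\le n\sum_jV(j/2)$. Hence $Z_n\ge e^{-(C_0-1)n}$ for some $C_0$, and
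$$Q_n(H_n>C_0n)\le e^{-n}.\tag{1}$$

For a coordinate $i$ and a set $\tau\subset\{0,\dots,n\}$, let $\Phi_{i,\tau}$ change the sign of the $i$-th coordinate of $\xi_t$ whenever $|\tau\cap[0,t)|$ is odd. For $\varepsilon\ge0$, let $\mathcal G_n(\varepsilon)$ be the event that $H_n\le C_0n$ and
$$H_n-H_n\circ\Phi_{i,\tau}\le 3|\tau|\log\frac{e(n+1)}{|\tau|}+\varepsilon n\qquad\text{for all $i$ and all }\tau\ne\emptyset .\tag{2}$$

**Lemma 1.** *$Q_n(\mathcal G_n(\varepsilon)^c)\le e^{-n}+(d/n)e^{-\varepsilon n}$.*

*Proof.* Each $\Phi=\Phi_{i,\tau}$ preserves $P$, so
$$Q_n(H_n-H_n\circ\Phi\ge g)\le Z_n^{-1}e^{-g}E[e^{-H_n\circ\Phi}]=e^{-g}.$$
There are at most $(e(n+1)/m)^m$ sets $\tau$ of size $m$, and this quantity is at least $e(n+1)$ for $1\le m\le n+1$. A union bound and (1) finish the proof. ∎

Let $x_0,\dots,x_n$ be the $i$-th coordinate of the path. For $\delta>0$, put
$$T_i(\delta)=\max\sum_{j=1}^k\big(|x_{t_j}-x_{t_{j-1}}|-\delta\big),\qquad A(\delta)=\sum_{i=1}^dT_i(\delta).$$
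The maximum is over all $k\ge0$ and $0\le t_0<\dots<t_k\le n$. The function $A$ is nonincreasing, and $0\le A\le dn$.

Fix a maximiser and write $k=k_i(\delta)$. We call the intervals $[t_{j-1},t_j]$ its *legs*. Using the same times for $2\delta$ gives
$$T_i(2\delta)\ge T_i(\delta)-k_i(\delta)\,\delta.\tag{3}$$

**Lemma 2.** *Suppose $k\ge1$, and set $t_{-1}=0$ and $t_{k+1}=n$.*

*(a) The increments of $x$ over the legs alternate in sign and have size at least $\delta$. In particular, each leg lasts at least $\delta$ steps.*

*(b) For $0\le j\le k$, the value $x_{t_j}$ is the maximum or the minimum of $x$ on $[t_{j-1},t_{j+1}]$.*

*(c) $|x_0-x_{t_0}|\le\delta$ and $|x_n-x_{t_k}|\le\delta$.*

*Proof.* If a property failed, the sum could be increased as follows.

Two consecutive increments that do not have opposite signs can be merged, which gains $\delta$. A first or last leg of height $h<\delta$ can be dropped, which gains $\delta-h$. For any other leg of height $h<\delta$, deleting both its endpoints gains at least $2\delta-2h$. This proves (a).

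For (b), move $t_j$ to a more extreme point. For (c), add the time $0$ or $n$. ∎

We *unfold* the path by applying $\Phi_{i,\tau}$ with $\tau=\{t_0,\dots,t_k\}$. The points of $\tau$ cut any interval $[a,b]$ into pieces. By (a) and (b), the increments of $x$ over these pieces alternate weakly in sign, so after unfolding they all have the same sign.

Let $u^+$ and $u^-$ be the total sizes of the positive and of the negative increments. Unfolding replaces $|x_b-x_a|=|u^+-u^-|$ by $u^++u^-$. Therefore
$$|S_b-S_a|^2\ \text{ increases by exactly }\ 4u^+u^- .\tag{4}$$
In particular, no term of $H_n$ increases. We will estimate the decrease through
$$W(r)-W\big(\sqrt{r^2+h}\big)\ge c\,h\,R^{-s-2}\qquad\text{for } R\ge1,\ 0\le r\le4R,\ 0\le h\le R^2,\tag{5}$$
which follows from the mean value theorem.

We also need to compare $A$ with local velocities. Given $1\le m\le n$, let $\zeta_a=(S_{a+m}-S_a)/m$ for $0\le a\le n-m$, and $\zeta_a=0$ for larger $a$. These are the increments of a moving average of $S$ that stays within distance $m$ of $S$. Hence
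$$|S_b-S_a|\le2m+\sum_{a\le t<b}|\zeta_t|,\qquad\text{and}\qquad A(\delta)\le\sum_t\|\zeta_t\|_1\ \text{ if }\delta\ge2m.\tag{6}$$
Testing $T_i$ on the $m$ arithmetic progressions of step $m$, and averaging, gives for every $\delta$
$$A(\delta)\ge\sum_t\|\zeta_t\|_1-\frac{d\delta n}{m}.\tag{7}$$

### 2.2. Equilibrium measures

In this subsection $V_0=0$. Let $\nu$ be a shift-invariant law on bi-infinite sequences of steps. Let $D_n(\nu)$ be the relative entropy of its first $n$ steps with respect to $P$, and put
$$I(\nu)=\lim_n\frac{D_n(\nu)}n=\sup_n\frac{D_n(\nu)}n,\qquad F(\nu)=I(\nu)+\sum_{j\ge1}E_\nu V(|S_j|).$$
The functional $I$ is lower semicontinuous and affine, and it equals the average of its values on the ergodic components of $\nu$ [4, Chapter 15]. The last property passes to $F$.

Since $Z_{n+m}\le Z_nZ_m$, the limit $f=-\lim n^{-1}\log Z_n$ exists, and it is finite. By Jensen's inequality,
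$$-\log Z_n\le D_n(\nu)+E_\nu H_n\le nF(\nu),$$
so $F\ge f$. An *equilibrium measure* is an ergodic $\nu$ with $F(\nu)=f$. Its *drift* is $E_\nu\xi_1$.

Let $\nu_n$ be the shift-invariant law obtained by concatenating independent $Q_n$-blocks and shifting by a uniform element of $\{0,\dots,n-1\}$. The space of step sequences is compact, so $(\nu_n)$ has subsequential limits. If $\nu_n\to\nu$ along a subsequence, then along that subsequence
$$\frac1nE_{Q_n}\sum_{t<n}\phi(\zeta_t)\to E_\nu\,\phi(S_m/m)\tag{8}$$
for every $m$ and every continuous $\phi$.

**Lemma 3.** *(a) Almost every ergodic component of a subsequential limit of $(\nu_n)$ is an equilibrium measure.*

*(b) Let $\nu$ be an equilibrium measure, and let $B_n$ be sets of $n$-step paths with $\nu(B_n)\to1$. Then $Q_n(B_n)\ge e^{-o(n)}$.*

*Proof.* Write $D(\cdot\|\cdot)$ for relative entropy. We have $I(\nu_n)=D(Q_n\|P)/n$ and
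$$\sum_{j\le m}E_{\nu_n}V(|S_j|)\le\frac{E_{Q_n}H_n+\beta m^2}{n}.$$
Moreover $D(Q_n\|P)+E_{Q_n}H_n=-\log Z_n$. Letting $n\to\infty$ and then $m\to\infty$, we find $F(\nu)\le f$ for every subsequential limit $\nu$. Since $F\ge f$ on each component, (a) follows.

For (b), let $\nu'$ be the law of the first $n$ steps under $\nu(\cdot\,|B_n)$. Relative entropy and energy are nonnegative, so
$$D(\nu'\|P)+E_{\nu'}H_n\le\frac{nf+\log2}{\nu(B_n)}=nf+o(n).$$
By Jensen's inequality, the left side is at least $-\log E[e^{-H_n};B_n]$. ∎

Suppose that $\nu$ is ergodic with drift $u\ne0$. A time $t\in[0,n]$ is *$(\eta,T)$-good* if
$$|S_a-S_t-(a-t)u|\le\eta|u||a-t|+T\qquad\text{for all }a\in[0,n].\tag{9}$$
For fixed $\eta>0$, the ergodic theorem shows that the inequality holds for $t=0$ and all $a\in\mathbb Z$ with probability tending to one as $T\to\infty$. By a second use of the ergodic theorem, there is $T=T(\eta)$ such that
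$$\nu\big(\text{at most $n/8$ times in $[0,n]$ are not $(\eta,T)$-good}\big)\to1.\tag{10}$$

## 3. Proof of the main result

Throughout this section $1<s<2$ and $\alpha=(2-s)/4$.

### 3.1. Estimates on zigzags

Here $V_0$ is arbitrary. The first estimate is crude, and serves only to start an induction on scales.

**Lemma 4.** *If $H_n\le C_0n$, $\delta\ge1$ and $n\ge C\delta^s$, then $A(\delta)\ge cn\delta^{1-s}$.*

*Proof.* Take $\lfloor n/m\rfloor\ge n/(2m)$ disjoint blocks of $m$ consecutive times. Suppose that on some block every coordinate oscillates by less than $3\delta$. Then this block contributes at least $\beta\binom m2W(3\delta\sqrt d)$ to $H_n$. We choose $m$ of order $\delta^s$ so that this is at least $4C_0m$. There are then at most $n/(4m)$ such blocks.

So at least $n/(4m)$ blocks have a coordinate that oscillates by $3\delta$ or more. If this happens for coordinate $i$ on $p$ blocks, we select two times in each of them and get $T_i(\delta)\ge3\delta p-2\delta p$. Hence $A(\delta)\ge\delta n/(4m)$. ∎

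The next lemma is the heart of the proof.

**Lemma 5.** *There is a constant $\delta_1$ with the following property. Let $\delta\ge\delta_1$ and $\varepsilon\delta^3\le1$. On $\mathcal G_n(\varepsilon)$, if $A(\delta)\ge n/\delta$, then*
$$A(\delta)-A(2\delta)\le d\,\delta^{-\alpha}A(\delta)+C\sqrt{\delta n}.$$

*Proof.* Fix $i$, and write $k=k_i(\delta)$ and $A=A(\delta)$. By (3), it suffices to prove that $k\delta\le\delta^{-\alpha}A$ or $k\delta\le32\sqrt{d\delta n}$. Suppose that both inequalities fail, and set
$$R=16\,(A/k+d\delta).$$
The first failure, together with $A\ge n/\delta$, gives
$$n/k\le\delta^3,\qquad R\le C\delta^{1+\alpha}.\tag{11}$$
The second gives $k\ge32R/\delta$. Indeed, otherwise $(k\delta)^2<512\,\delta(A+dk\delta)\le1024\,d\delta n$, because $A\le dn$ and $k\delta\le n$. In particular $k\ge512$.

**Step 1.** Call an index $1\le l\le k/2$ *usable* if the following two conditions hold:

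- over each of the legs $2l-1$ and $2l$, the displacement of $S$ has norm at most $R$;
- $R\le t_{2l-2}$ and $t_{2l}\le n-R$.

The definition of $A$ gives $\sum_{j=1}^k|S_{t_j}-S_{t_{j-1}}|\le A+dk\delta$, so the first condition excludes at most $k/16$ indices. Each leg lasts at least $\delta$ steps, so the second excludes at most $R/\delta+2\le k/32+2$. Thus at least $k/4$ indices are usable.

**Step 2.** For a usable $l$, consider the set of pairs of times
$$\mathcal B_l=\{(a,b):\ t_{2l-2}-R\le a\le t_{2l-2},\ \ t_{2l}\le b\le t_{2l}+R\}.$$
It has at least $R^2$ elements, and each of them satisfies $|S_b-S_a|\le4R$.

Suppose that $(a,b)$ belongs to $p\ge1$ of these sets. The corresponding times $t_{2l-2}$ lie in $[a,a+R]$ and are at least $2\delta$ apart, so $p\le R/\delta$ and $p\delta^2\le R^2$. The interval $[a,b]$ contains at least $p$ rising legs and $p$ falling legs. By (4), unfolding increases $|S_b-S_a|^2$ by at least $p\delta^2$. By (5), the energy of this pair falls by at least $cp\delta^2R^{-s-2}$.

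Summing over all pairs and using (11),
$$H_n-H_n\circ\Phi_{i,\tau}\ge c\,k\,\delta^2R^{-s}\ge c\,k\,\delta^{2-s-s\alpha}\ge c\,k\,\delta^{2\alpha}.$$
On the other hand, (11) gives $\varepsilon n\le k$, and then (2) bounds the left side by $Ck\log\delta$. This is impossible when $\delta_1$ is large. ∎

Let $\Delta_n$ be the smallest power of two that is at least $n^{1-\alpha/2}$. At this scale there is no zigzag at all.

**Lemma 6.** *For large $n$, on $\mathcal G_n(0)$ we have $\|S_n\|_1\ge A(\Delta_n)-d\Delta_n$.*

*Proof.* Let $\delta=\Delta_n$, and suppose that $k=k_i(\delta)\ge2$. For $1\le j<k$, consider the pairs
$$a\in[t_{j-1},\,t_{j-1}+\delta/2],\qquad b\in[t_{j+1}-\delta/2,\,t_{j+1}].$$
There are at least $\delta^2/4$ of them, and different values of $j$ give different pairs. For each pair, $u^+$ and $u^-$ are both at least $\delta/2$. By (4), and (5) with $R=n$, unfolding lowers the energy by at least
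$$c(k-1)\delta^4n^{-s-2}\ge c(k-1)n^{2\alpha}.$$
This contradicts (2) for large $n$.

Hence $k\le1$ for every coordinate. Lemma 2(c) now gives $T_i(\delta)\le|x_n-x_0|+\delta$, and we sum over $i$. ∎

### 3.2. Proof of Theorem 1(i)

Since $s<2$, we can fix a power of two $\delta_0\ge\delta_1$ so large that

- Lemma 4 gives $A(\delta_0)\ge2n/\delta_0$ for large $n$, and
- $d\sum_{j\ge0}(2^j\delta_0)^{-\alpha}\le1/4$.

We claim that for large $n$, on $\mathcal G_n(\varepsilon)$,
$$A(\delta)\ge n/\delta_0\qquad\text{for all powers of two $\delta\in[\delta_0,\Delta_n]$ with }\varepsilon\delta^3\le1.\tag{12}$$
Assume that this holds at the scales smaller than $\delta$. Then Lemma 5 applies at each of them, and summing gives
$$A(\delta)\ge\tfrac34A(\delta_0)-C\sqrt{\Delta_nn}\ge\frac{3n}{2\delta_0}-o(n).$$
This proves (12) by induction.

Now take $\varepsilon=0$. By (12) and Lemma 6, $\|S_n\|_1\ge n/(2\delta_0)$ on $\mathcal G_n(0)$ for large $n$. Lemma 1 completes the proof of Theorem 1(i). ∎

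Summing Lemma 5 from $\delta$ up to $\Delta_n$ gives a further bound, which we will use below. For each fixed power of two $\delta\ge\delta_0$, on $\mathcal G_n(0)$,
$$\|S_n\|_1\ge A(\delta)-Cn\delta^{-\alpha}-o(n).\tag{13}$$

### 3.3. Uniqueness of the speed

From now on $V_0=0$.

**Lemma 7.** *Every equilibrium measure has nonzero drift.*

*Proof.* Suppose that $\nu$ has drift zero. Choose $m$ with $E_\nu\|S_m\|_1\le m/(4\delta_0)$. By the ergodic theorem, the event
$$B_n=\Big\{\sum_t\|\zeta_t\|_1\le \frac n{2\delta_0}\Big\}$$
has $\nu$-probability tending to one.

Fix a power of two $\delta\ge\max(\delta_0,2m)$, and put $\varepsilon=\delta^{-3}$. By (6) and (12), $B_n$ is disjoint from $\mathcal G_n(\varepsilon)$ for large $n$. Then $Q_n(B_n)$ is exponentially small by Lemma 1, which contradicts Lemma 3(b). ∎

**Lemma 8.** *In the isotropic case, the drifts of all equilibrium measures have the same norm.*

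*Proof.* Suppose not. By isotropy and Lemma 7, there are equilibrium measures $\nu^1,\nu^2$ with drifts $v_1e_1$ and $v_2e_1$, where $0<v_1<v_2$. We interleave two paths that are typical for these measures. In this proof, constants may also depend on $v_1$ and $v_2$.

**Step 1.** Fix a small $\eta\in(0,1/4)$. Choose $T$ as in (10) for both measures, and then a large integer $L\ge T/(\eta v_1)$.

Let $B_n^i$ be the set of paths for which, relative to the drift $v_ie_1$,

- at most $n/8$ times fail to be $(\eta,T)$-good, and
- the times $0$ and $n$ are $(\eta,\log n)$-good.

Then $\nu^i(B_n^i)\to1$.

Put $N=\lfloor n/(4L)\rfloor$. We cut a path of $B_n^i$ at $N-1$ times, each being the first $(\eta,T)$-good time that comes at least $L$ steps after the previous cut (or after $0$). This gives $N$ blocks, each with at least $L$ steps.

Given a pair of paths in $B^1_n\times B^2_n$, concatenate their blocks alternately. The result has $2n$ steps. For fixed cutting times, this operation only permutes the steps, so it preserves $P$. The number of possible choices of cutting times is at most $\binom{2n}{2N-1}\le(CL)^{2N}$.

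**Step 2.** Call a pair $a<b$ *separated* if a junction between blocks lies strictly between $a$ and $b$. The other pairs have the same total energy before and after interleaving.

Consider any one of the three paths. Let $z$ be the continuous function of time that has slope $v_i$ on the blocks coming from path $i$. Apply (9) to each of the pieces into which the junctions divide $[a,b]$. For a complete block, the error $T$ is absorbed by the choice of $L$. So a separated pair satisfies
$$\big||S_b-S_a|-(z_b-z_a)\big|\le2\eta(z_b-z_a)+2T.\tag{14}$$

The only exceptions are pairs of the new path that straddle its first or its last junction. For these, (14) holds with $\log n$ in place of $T$. Their total energy is $O(\log^2n+n^{2-s})=o(n)$.

The function $z$ maps each block onto an interval $J\subset\mathbb R$. Let $\rho_J\in\{1/v_1,1/v_2\}$ be the reciprocal of its slope there, and define
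$$K(J,J')=\int_J\int_{J'}|x-y|^{-s}\,dy\,dx,\qquad \mathcal E=\sum_{J<J'}\rho_J\rho_{J'}K(J,J').$$
Then $\mathcal E$ is the sum, over separated pairs, of the integral of $(z_{b'}-z_{a'})^{-s}$ over $(a',b')\in[a,a+1]\times[b-1,b]$. These integrals are finite because $s<2$, and those of the exceptional pairs add up to $O(n^{2-s})$.

Once $b-a$ exceeds a constant depending on $\eta$ and $T$, (14) shows that this integral equals $(1+O(\eta))W(|S_b-S_a|)$. Each junction separates only boundedly many pairs with smaller $b-a$. The energy of the separated pairs is therefore
$$(1+O(\eta))\,\beta\,\mathcal E+O_{\eta,T}(N)+o(n).\tag{15}$$

**Step 3.** We have $K(J,\mathbb R\setminus J)=\kappa|J|^{2-s}$, with $\kappa=2/((s-1)(2-s))$. Summing over all $2N$ blocks, put
$$\Sigma=\frac\kappa2\sum_J\rho_J^2|J|^{2-s}.$$
By concavity, $\Sigma\le CNL^{2-s}$.

In each of the original paths $\rho$ is constant, so their two values of $\mathcal E$ add up to $\Sigma-O(n^{2-s})$. For the new path we write $\rho\rho'=\frac12(\rho^2+\rho'^2)-\frac12(\rho-\rho')^2$, and obtain
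$$\mathcal E\le\Sigma-\frac12\Big(\frac1{v_1}-\frac1{v_2}\Big)^2\sum_{J<J'\text{ adjacent}}K(J,J')\le\Sigma-cNL^{2-s}.$$

Choose $\eta$ small and then $L$ large. By (15), interleaving lowers the energy by at least $cNL^{2-s}-o(n)$. Step 1 and Lemma 3(b) now give
$$(CL)^{2N}Z_{2n}\ge e^{cNL^{2-s}-o(n)}Z_n^2 .$$
Since $Z_{2n}=e^{o(n)}Z_n^2$, it follows that $cL^{2-s}\le2\log(CL)$. This is false for large $L$. ∎

### 3.4. Proof of Theorem 1(ii)

Let $v>0$ be the common norm of the drifts. The rescaled paths are $1$-Lipschitz after linear interpolation, so their laws are tight. Take any subsequence along which they converge in law to a process $\gamma$ and $\nu_n$ converges to a measure $\nu$. This measure is invariant under orthogonal maps. By Lemmas 3(a) and 8, $S_m/m$ converges $\nu$-almost surely to a vector with the law of $vU$.

By (8) with $\phi(x)=\big||x|-v\big|$,
$$\lim_{m\to\infty}\lim_n\ \frac1nE_{Q_n}\sum_{t<n}\big||\zeta_t|-v\big|=0 .$$
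The first inequality in (6) then shows that $\gamma$ is almost surely $v$-Lipschitz.

In the other direction, (13), (7), (8) and Lemma 1 give
$$E\|\gamma_1\|_1\ge \frac{E_\nu\|S_m\|_1}m-\frac{d\delta}m-C\delta^{-\alpha}.$$
Letting $m\to\infty$ and then $\delta\to\infty$, we get $E\|\gamma_1\|_1\ge vE\|U\|_1$. By isotropy, $E\|\gamma_1\|_1=E|\gamma_1|\,E\|U\|_1$, so $E|\gamma_1|\ge v$.

Since $\gamma$ is $v$-Lipschitz and starts at $0$, this forces $|\gamma_1|=v$ and $\gamma_t=t\gamma_1$ almost surely. The direction of $\gamma_1$ is uniform by isotropy. Every subsequential limit is thus the one stated. ∎

## 4. Chains with a faster decaying repulsion

We now prove Theorem 2. If an equilibrium measure had a drift, we could insert one corner into its paths every $L$ steps or so. The choice of position gives each corner an entropy close to $\log L$, and for $s\ge2$ this will exceed its cost in energy.

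**Lemma 9.** *Under the assumptions of Theorem 2, every equilibrium measure has drift zero.*

*Proof.* Suppose that $\nu$ has drift $u\neq0$. Let $g$ be a rotation that preserves the step law and is such that the angle $\theta$ between $u$ and $gu$ lies in $(0,\pi/2]$. In the lattice case, we take a quarter turn in a coordinate plane on which $u$ has nonzero projection. In the isotropic case, $\theta$ may be chosen as small as we wish.

Put $\eta=\theta/16$, choose $T$ as in (10), and let $L\ge T/(\eta|u|)$ be a large integer. Below, $C$ may depend on $u$, and $C_*$ may also depend on $\theta$ and $T$. Neither depends on $L$.

**Step 1.** Let $B_n$ be the event in (10), and let $N=\lfloor n/(5L)\rfloor$. Consider the windows $[2jL,(2j+1)L)$ for $0\le j<\lfloor n/(2L)\rfloor$. On $B_n$, at most $n/(4L)$ of them contain fewer than $L/2$ good times. For large $n$, at least $N$ other windows remain.

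Take the first $N$ of these, and mark one good time in each. There are at least $(L/2)^N$ possible markings. Given a marking, apply $g$ to every step that is preceded by an odd number of marks. For fixed marks, this map preserves $P$.

**Step 2.** We bound the number of markings that can produce a given path. For large $n$, there are at most $8^N$ choices for the set of windows.

Suppose that two markings use the same windows and produce the same path, and that their marks in some window are $t<t'$. Consider the displacement of the resulting path over $[t,t']$. By (9), it lies within $\eta|u|(t'-t)+T$ of both $(t'-t)u$ and $(t'-t)gu$. Since $|u-gu|\ge\theta|u|/2$, we get $t'-t\le C_*$.

So at most $C_*^N$ markings can produce a given path.

**Step 3.** Only pairs $a<b$ that have a mark strictly between them can change their energy. At most $\min(Nj,n)$ such pairs have $b-a=j$. By (9), their old distance is at most
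$$(1+\eta)|u|j+2T.$$
To bound their new distance, project on the direction of $u+gu$, and apply (9) to each of the pieces into which the marks divide $[a,b]$. Consecutive marks are at least $L$ apart, so the new distance is at least
$$\big(\cos(\theta/2)-2\eta\big)|u|j-2T.$$

Here $\cos(\theta/2)-2\eta\ge\max(1/2,\,1-\theta)$. The energy of the pair therefore increases by at most $C\theta j^{-s}$ when $j\ge C_*$, and by at most $\beta$ otherwise. The total increase is at most
$$C_*N+C\theta\sum_{j\ge1}\min(Nj,n)\,j^{-s}\le N\Lambda,\qquad\text{where }\ \Lambda=\begin{cases}C_*&\text{if }s>2,\\ C_*+C\theta\log L&\text{if }s=2.\end{cases}$$

Combining the three steps,
$$C_*^N\,Z_n\ge(L/2)^Ne^{-N\Lambda}\,Z_n\,Q_n(B_n).$$
By Lemma 3(b), this implies $\log L\le\Lambda+C_*$.

When $s>2$, this is false for large $L$. When $s=2$, we are in the isotropic case. We then choose $\theta$ with $C\theta\le1/2$ before taking $L$ large, and reach the same contradiction. ∎

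*Proof of Theorem 2.* Take any subsequence along which $\nu_n$ converges, with limit $\nu$. By (6) and (8), along this subsequence and for every $m$,
$$\limsup_n\frac1nE_{Q_n}\max_{a\le n}|S_a|\le\frac{E_\nu|S_m|}{m}.$$
By Lemmas 3(a) and 9 and the ergodic theorem, the right side tends to $0$ as $m\to\infty$. ∎
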